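\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\renewcommand\O{\mathcal O}
\newcommand\PP{\mathbb P}
\newcommand\C{\mathbb C}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\LL{\mathbb L}
\newcommand\DD{\mathbb D}
\newcommand\TT{\mathbb T}
\newcommand\MM{\mathfrak M}
\newcommand\NN{\mathfrak N}
\newcommand\QQ{\mathfrak Q}
\newcommand\Sg{\mathfrak S}
\newcommand\II{\mathcal I}
\newcommand\BPS{\mathcal{BPS}}
\newcommand\git{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\MHM}{MHM}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dt}{DT}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
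\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem*{rmk}{Remark}
\newtheorem*{exa}{Example}

\title{D0-D6 cohomology and higher genus GW invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the BPS cohomology of D0-D6 states of every rank and charge on a Calabi-Yau 3-fold. The direct image of the BPS sheaf on the symmetric product is pure and splits according to partitions. The multiplicity spaces are the intersection cohomology groups of torus quotients of a Grassmannian. They carry exactly the same information as the Gromov-Witten invariants, in all genera, of a family of orbifold blowups of weighted projective planes. Taking Euler characteristics gives Stoppa's genus zero D0-D6/GW correspondence.
\end{abstract}

\maketitle

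\section{Introduction}

\subsection{A decomposition theorem for D0-D6 states}
Let $X$ be a smooth connected complex projective Calabi-Yau threefold with $H^1(\O_X)=0$, and let $\chi$ be its Euler characteristic. A \emph{D0-D6 state} of charge $(a,r)$ is a triple $(V,F,s)$, where $V$ is a vector space of dimension $r$, $F$ is a sheaf of length $a$, and $s\colon V\otimes\O_X\to F$. It is \emph{semistable} if $r'a\le ra'$ for the charge $(a',r')$ of every subtriple. For $a,r\ge1$ this forces $s$ to be onto, and the state is the torsion free sheaf $\ker s$, of Chern character $(r,0,0,-a)$; see \cite[Section 2]{toda}.

Joyce-Song theory \cite{js} counts semistable states by rational numbers
\[\overline{\dt}(a,r)=\sum_{n\mid(a,r)}\frac1{n^2}\,\Omega\Big(\frac an,\frac rn\Big).\]
Stoppa \cite{sto} found that these counts are sums of genus zero Gromov-Witten invariants of orbifold blowups of weighted projective planes. The number of blowups depends on $\chi$. We lift his correspondence from numbers to cohomology. In doing so we extend it to all genera, and we find each individual Gromov-Witten invariant inside the D0-D6 theory of $X$.

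Let $\MM=\MM_{a,r}$ be the stack of all triples of charge $(a,r)$. Let $p\colon\MM^{ss}\to M_{a,r}$ be the good moduli space of its semistable locus. We write $\pi$ for the map from either $\MM$ or $M_{a,r}$ to $\Sym^aX$ given by the cycle of $F$. The stack $\MM$ is d-critical in the sense of \cite{joyce}, and we will see that it has a natural orientation. So it carries a perverse sheaf of vanishing cycles $\varphi$ \cite{bbdjs,bbbj}. Following \cite{dm,todagv}, the \emph{BPS sheaf} is
\[\BPS_{a,r}={}^p\mathcal H^1\big(p_*\varphi|_{\MM^{ss}}\big).\]
For coprime $a,r$ it is the usual Donaldson-Thomas sheaf of $M_{a,r}$. It underlies a mixed Hodge module, whose normalisation is fixed in section \ref{bps_sect}.

Let $\lambda=(\lambda_1,\dots,\lambda_\ell)$ be a partition of $a$, with $k_j$ parts equal to $j$. Split $\C^a$ into blocks of sizes $\lambda_i$. Let $\TT_\lambda\subset\SL_a$ consist of the matrices which are scalar on each block, and put
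\[Y_{\lambda,r}=\Gr(r,a)\git\TT_\lambda\qquad(0<r<a),\]
using the Pl\"ucker linearisation. This is a projective variety of dimension $r(a-r)+1-\ell$. We let $Y_{(a),a}$ be a point, and $Y_{\lambda,r}=\emptyset$ in all other cases with $r\geq a$. The group $\Sg_\lambda=\prod_j\Sg_{k_j}$ acts on $Y_{\lambda,r}$ by permuting blocks of equal size. It also acts on $X^\ell$, preserving the map
\[\Delta_\lambda\colon X^\ell\to\Sym^aX,\qquad (x_i)\mapsto\sum\lambda_ix_i.\]
Put $\LL=\Q(-1)[-2]$ and $\delta=r(a-r)+2a+1$.

\begin{thm}\label{main}
For all $a,r\ge1$ there is an isomorphism of complexes of mixed Hodge modules on $\Sym^aX$
\begin{equation}\label{decomp}
\pi_*\BPS_{a,r}[-\delta]\cong\bigoplus_{\lambda\vdash a}\Big(\IH^*(Y_{\lambda,r})\otimes\Delta_{\lambda*}\Q_{X^{\ell}}\Big)^{\Sg_\lambda}\otimes\LL^{a-\ell},
\end{equation}
where $\ell$ is the length of $\lambda$. The groups $\IH^*(Y_{\lambda,r})$ are of Tate type and lie in even degrees. More generally \eqref{decomp} holds for every smooth connected quasi-projective threefold $X$ and every d-critical structure on $\MM_{a,r}$.
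\end{thm}

In particular $H^1(\O_X)=0$ is needed only to regard triples as sheaves. We make no assumption on $\pi_1(X)$, on $\gcd(a,r)$, or on the existence of orientation data.

\begin{cor}\label{numbers}
Let $X$ be a projective Calabi-Yau threefold with $H^1(\O_X)=0$. The Hodge structure on $H^{k-\delta}(M_{a,r},\BPS_{a,r})$ is pure of weight $k$, and isomorphic to
\[\bigoplus_{\lambda\vdash a}\IH^{k-2(a-\ell)}\big(Y_{\lambda,r}\times X^\ell\big)^{\Sg_\lambda}(\ell-a).\]
The Euler characteristic of $H^*(M_{a,r},\BPS_{a,r})$ is the Joyce-Song BPS number, and
\begin{equation}\label{closed}
\Omega(a,r)=(-1)^{r(a-r)+1}\sum_{\lambda\vdash a}\frac1{|\Sg_\lambda|}\sum_{\sigma\in\Sg_\lambda}\tr\big(\sigma\mid\IH^*(Y_{\lambda,r})\big)\,\chi^{c(\sigma)},
\end{equation}
where $c(\sigma)$ is the number of cycles of $\sigma$ on $\{1,\dots,\ell\}$. If $\chi>0$ and $r\le a$, then $(-1)^{r(a-r)+1}\Omega(a,r)\ge\binom ar\chi$.
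\end{cor}

Thus the identities $\Omega(a,r)=\Omega(a,a-r)$ and $\Omega(a,a)=-\chi$, suggested in \cite{sto}, come from isomorphisms of Hodge structures. The first reflects $\Gr(r,a)\cong\Gr(a-r,a)$. For the second, only $\lambda=(a)$ contributes.

\subsection{A D0-D6/GW correspondence in all genera}
Let $h=\gcd(a,r)$. Consider the toric surface with rays $(-1,0)$, $(0,-1)$, $(a,r)/h$ and corresponding divisors $D_1,D_2,D_{out}$. A \emph{graded partition} $P=(p^j_k)_{j,k\ge1}$ of $a$ is a family of nonnegative integers with sum $|P|=a$ and $j\mid p^j_k$. Make an orbifold blowup of order $j$ on $D_1$ for each part $p^j_k$, and one ordinary blowup on $D_2$. Let $N_g[P,r]$ be the genus $g$ invariant counting curves with multiplicities $p^j_k$ and $r$ at these points, and tangency of order $h$ to $D_{out}$. The definition is recalled in section \ref{gw_sect}. The series
\[F_{a,r}=\sum_{|P|=a}\sum_{g\ge0}N_g[P,r]\,\hbar^{2g-1}\prod_{j,k}(-s^j_k)^{p^j_k/j}\]
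is symmetric in each set of variables $s^j=(s^j_1,s^j_2,\dots)$. So it is a polynomial in the power sums $\mathsf p_n(s^j)=\sum_k(s^j_k)^n$.

Put $v=e^{i\hbar/2}$ and $[j]_v=(v^j-v^{-j})/(v-v^{-1})$. On the side of $X$ put
\[\omega_X(v)=\sum_kb_k(X)(-v)^{k-3},\qquad\Omega(a,r;v)=\sum_k\dim H^k(M_{a,r},\BPS_{a,r})(-v)^k.\]
Let $F^X_{a,r}$ be the image of $F_{a,r}$ under the substitution
\begin{equation}\label{subst}
\mathsf p_n(s^j)\mapsto[j]_{v^n}\,\omega_X(v^n).
\end{equation}
This amounts to one blowup of order $j$ for each element of a basis of $H^*(X\times\PP^{j-1})$, weighted according to its degree, with even classes counted negatively.

\begin{thm}\label{gw}
Let $X$ be as in Theorem \ref{main} and let $a,r\ge1$.
\begin{enumerate}
\item The BPS Betti numbers and the Gromov-Witten invariants satisfy
\begin{equation}\label{allgenus}
F^X_{a,r}=(-1)^{r(a-r)+1}\sum_{n\mid(a,r)}\frac{\Omega(a/n,r/n;v^n)}{2n\sin(n\hbar/2)}.
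\end{equation}
\item Let $P_\lambda$ be the graded partition with $p^j_k=j$ for $k\le k_j$ and no other nonzero parts. Its invariants are given by the multiplicity space of $\lambda$ in \eqref{decomp}:
\[\sum_{g\ge0}N_g[P_\lambda,r]\,\hbar^{2g-1}=\frac{\sum_k\dim\IH^{k}(Y_{\lambda,r})\,v^{k-\dim Y_{\lambda,r}}}{2\sin(\hbar/2)\prod_i[\lambda_i]_v}.\]
\item For any one $X$, the complexes $\pi_*\BPS_{a,r}$, $a,r\ge1$, determine every invariant $N_g[P,r]$. Conversely they are determined by $X$ and these invariants.
\end{enumerate}
\end{thm}

At $v=1$ the substitution \eqref{subst} becomes $\mathsf p_n(s^j)\mapsto-j\chi$. For $\chi<0$ this sets $j|\chi|$ of the variables $s^j_k$ equal to $1$, and the others to $0$. With Corollary \ref{numbers}, the leading term of \eqref{allgenus} then reads as follows, for coprime $a,r$:
\begin{equation}\label{genuszero}
\exp\bigg(\sum_{h\ge1}\sum_{|P|=ha}(-1)^{m(P)}hN_0[P,hr]z^h\bigg)=\prod_{h\ge1}\big(1-(-1)^{hr(a-r)}z^h\big)^{h\Omega(ha,hr)}.
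\end{equation}
Here $m(P)=\sum p^j_k/j$, and $P$ has parts $p^j_k$ with $k\le j|\chi|$. The coefficients on the left are polynomials in $\chi$, and with these polynomials \eqref{genuszero} holds for $\chi\geq0$ too. This is Stoppa's correspondence. The formula printed in the first version of \cite{sto} has different signs, lengths $j\chi$, and exponents $\Omega$ in place of $h\Omega$. We do not use that formula.

\subsection{Comparison with earlier work}
The numerical wall-crossing identity for D0-D6 states is due to Kontsevich-Soibelman \cite[Section 6.5]{ks}. Stoppa \cite{sto} verified it, and the integrality of $\Omega(a,r)$, for $r\le3$. Toda \cite{toda} treated $r=2$. Nagao \cite{nagao} proved integrality and the symmetry $r\leftrightarrow a-r$ in all ranks, by finding a quiver with the same numerical wall-crossing. We borrow this idea, and the quiver in Proposition \ref{mult} is his quiver for $\chi=1$. These results depend on $X$ only through $\chi$.

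Motivic refinements are known for Hilbert schemes of points \cite{bbs} and for Quot schemes \cite{ric,crr}, where there is no quotient by $\GL_r$. In rank $0$ the BPS sheaf of $\C^3$ was computed by Davison \cite{dav}, and Toda applied this locally on a general $X$ in \cite[Section 3]{todagv}. We know of no earlier computation of the BPS cohomology of $M_{a,r}$ in higher rank. The shape of \eqref{decomp} is that of the theorem of G\"ottsche-Soergel \cite{gs} for surfaces.

On the side of curves we use Bousseau's extension \cite{bou} to all genera of the tropical vertex of Gross-Pandharipande-Siebert \cite{gps}. The invariants of ordinary blowups were related to quiver moduli in \cite{rw,bou}. Taken as a statement about $Y_{\lambda,r}$ alone, Theorem \ref{gw}(2) is an orbifold variant of those results. Symmetric group actions on the intersection cohomology of star quiver moduli are used by Tang \cite{tang} for another purpose. The new point here is that these representations are the multiplicities of the BPS sheaf of an arbitrary $X$. As in \cite{sto}, sheaves are compared with curves through wall-crossing, and we do not construct a map between their moduli spaces.

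\subsection{Plan of the paper}
In section \ref{quiver_sect} we solve the wall-crossing identity over an arbitrary $\lambda$-ring and treat $X=\C^3$. In section \ref{cy_sect} we put the d-critical structure in normal form along loops of configurations of points. This controls the monodromy and gives Theorem \ref{main} and Corollary \ref{numbers}. Section \ref{gw_sect} proves Theorem \ref{gw}. The appendix works out the charge $(4,2)$.

\section{Quiver side}\label{quiver_sect}

\subsection{Identity in the quantum torus}
Let $\Lambda$ be a $\lambda$-ring containing $\Q(v)$, whose Adams operations satisfy $\psi_n(v)=v^n$. We use power series over $\Lambda$ in symbols $z^\beta$, $\beta\in\Z^2_{\ge0}$, with product
\[z^\beta z^{\beta'}=v^{\langle\beta,\beta'\rangle}z^{\beta+\beta'},\qquad\langle(a,r),(a',r')\rangle=ar'-ra'.\]
To elements $\Omega_\beta\in\Lambda$, $\beta\neq0$, and a slope $\mu\in[0,\infty]$ we attach
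\begin{equation}\label{ray}
E_\mu=\exp\bigg(\sum_{r/a=\mu}(-1)^{r(a-r)}z^{(a,r)}\sum_{n\mid(a,r)}\frac{\psi_n(\Omega_{a/n,r/n})}{n(v^{-n}-v^n)}\bigg).
\end{equation}
Given $B=(B_1,B_2,\dots)$ in $\Lambda$, prescribe
\[\Omega_{j,0}=-v^{-1}B_j,\qquad\Omega_{0,1}=1,\qquad\Omega_{0,r}=0\quad(r>1).\]
By induction on $a+r$ there are unique elements $\Omega_{a,r}=\Omega_{a,r}(B)$, $a,r\ge1$, such that
\begin{equation}\label{wall}
E_0E_\infty=E_\infty\Big(\prod_{\infty>\mu>0}E_\mu\Big)E_0,
\end{equation}
where the slopes decrease from left to right. The same induction shows that $\Omega_{a,r}(B)$ is a universal polynomial over $\Q(v)$ in the $\psi_n(B_j)$. It is homogeneous of degree $a$ when $\psi_n(B_j)$ has degree $nj$.

For a virtual representation $R$ of $\Sg_\lambda$ with coefficients in $\Q(v)$, put
\[R(B)=\frac1{|\Sg_\lambda|}\sum_{\sigma\in\Sg_\lambda}\tr(\sigma\mid R)\prod_{j,n}\psi_n(B_j)^{c_{j,n}(\sigma)},\]
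where $c_{j,n}(\sigma)$ counts the $n$-cycles of $\sigma$ in the factor $\Sg_{k_j}$. When $R$ is a representation and the $B_j$ are classes of objects in a symmetric monoidal category, this is the class of $(R\otimes\bigotimes_iB_{\lambda_i})^{\Sg_\lambda}$. Monomials of degree $a$ in the $\psi_n(B_j)$ correspond bijectively to pairs of a partition $\lambda\vdash a$ and a conjugacy class in $\Sg_\lambda$. So there are unique virtual representations $R_{\lambda,r}$, independent of $\Lambda$ and $B$, with
\begin{equation}\label{universal}
\Omega_{a,r}(B)=\sum_{\lambda\vdash a}R_{\lambda,r}(B).
\end{equation}

\subsection{Solutions from quivers}
Let $\Gamma$ be a finite quiver whose only arrows are loops, with an odd number $g_i$ of them at the vertex $i$. Choose weights $w_i\ge1$. For a dimension vector $d$ put
\[|d|=\sum w_id_i,\qquad\nu(d)=\sum(g_i-1)d_i^2.\]
The even integer $\nu(d)$ is the dimension of the stack of representations. Let $S_d$ be the variety of semisimple representations. Direct sum gives finite maps $S_d\times S_{d'}\to S_{d+d'}$. Convolution along them, denoted by $\odot$, makes
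\[\Lambda_\Gamma=\bigoplus_dK_0(\MHM(S_d))\otimes_{\Z[\LL^{\pm1}]}\Q(v),\qquad\LL=v^2,\]
into a $\lambda$-ring \cite[Section 3]{mr}. Our $v$ is the $-\LL^{1/2}$ of that paper. The Grothendieck groups are free over $\Z[\LL^{\pm1}]$, so they embed in $\Lambda_\Gamma$.

Add to $\Gamma$ a vertex $\infty$ with $w_i$ arrows from $\infty$ to $i$. Let $\QQ_{d,r}$ be the stack of representations with dimension $r$ at $\infty$, so that
\[\dim\QQ_{d,r}=\nu(d)+r(|d|-r).\]
Define stability by the slope $r/|d|$. The moduli space $\widetilde M_{d,r}$ of semistable representations has a projective morphism $\pi$ to $S_d$ \cite{king}. Let $\II(\widetilde M_{d,r})$ be its intersection complex, shifted so as to equal $\Q$ on the smooth locus. We set it equal to $0$ if there is no stable representation. This convention also applies to $S_d=\widetilde M_{d,0}$.

\begin{prop}\label{quiver}
Put $B_j=\sum_{|d|=j}v^{-\nu(d)}[\II(S_d)]\in\Lambda_\Gamma$. Then
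\[\Omega_{a,r}(B)=(-v)^{-r(a-r)-1}\sum_{|d|=a}v^{-\nu(d)}\big[\pi_*\II(\widetilde M_{d,r})\big].\]
\end{prop}

\begin{proof}
Call the right hand side $\Omega'_{a,r}$. It has the prescribed values when $a=0$ or $r=0$, so it is enough to check \eqref{wall}.

Let $G$ be a product of general linear groups and $f\colon Z\to S_d$ a $G$-invariant map. The class of the stack $[Z/G]$ in $\Lambda_\Gamma$ is $[f_!\Q_Z]/[G]$. Put
\[A=\sum_{d,r}v^{-\dim\QQ_{d,r}}[\QQ_{d,r}]z^{(|d|,r)},\]
and define $A_\mu$ in the same way from the semistable stacks of slope $\mu$, with constant term $1$. The Euler form of the enlarged quiver is
\[e\big((d,r),(d',r')\big)=rr'-r|d'|-\sum(g_i-1)d_id_i'.\]
Its antisymmetrisation is $\langle(|d|,r),(|d'|,r')\rangle$. Extensions with subobject of dimension $\alpha$ and quotient of dimension $\alpha'$ form a vector bundle stack of rank $-e(\alpha',\alpha)$ over $\QQ_\alpha\times\QQ_{\alpha'}$. Semisimplification is additive in exact sequences, so the product of our series counts extensions, with the subobject on the left. Each representation has a unique subobject supported on $\Gamma$ with quotient supported at $\infty$. It also has a unique Harder-Narasimhan filtration. Therefore
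\[A_0A_\infty=A=A_\infty\Big(\prod_{\infty>\mu>0}A_\mu\Big)A_0.\]

The Euler form is symmetric on dimension vectors of a given slope. Under this hypothesis the theorem of Meinhardt-Reineke \cite[Theorem 1.1]{mr}, pushed forward to the varieties $S_d$, states that
\[1+\sum_{r/|d|=\mu}(-v)^{-\dim\QQ_{d,r}}[\QQ^{ss}_{d,r}]\,t^{(|d|,r)}=\Exp\bigg(\sum_{r/a=\mu}\frac{\Omega'_{a,r}}{v^{-1}-v}\,t^{(a,r)}\bigg).\]
Here the $t^\beta$ are commuting monomials, $\psi_n(t^\beta)=t^{n\beta}$, and $\Exp=\exp\sum_n\psi_n/n$. Since $\nu(d)$ is even, $(-1)^{\dim\QQ_{d,r}}=(-1)^{r(a-r)}$ for $a=|d|$. This sign is multiplicative along each ray. So we may replace $t^{(a,r)}$ by $(-1)^{r(a-r)}z^{(a,r)}$. We find that $A_\mu$ is the series \eqref{ray} for $\Omega'$, as required.
\end{proof}

\subsection{The multiplicity spaces}

\begin{prop}\label{mult}
The groups $\IH^*(Y_{\lambda,r})$ are of Tate type and lie in even degrees, and
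\[R_{\lambda,r}=(-v)^{-r(a-r)-1}\sum_kv^{k}\,\IH^{k}(Y_{\lambda,r}).\]
\end{prop}

\begin{proof}
Let $\Gamma$ have vertices $1,\dots,a$, one loop at each, and weights $w_j=j$. Then $\nu=0$ and $S_d=\prod_j\Sym^{d_j}\C$. Simple representations have dimension one, so $B_j$ is the class of the constant sheaf on the $j$th copy of $\C$. Take $d=(k_j)$. The component of \eqref{universal} on $S_d$ is then $R_{\lambda,r}(B)$.

Let $S_d^\circ$ be the locus where each loop has distinct eigenvalues. Let $\widehat S\to S^\circ_d$ be the connected $\Sg_\lambda$-cover which orders them. The restriction of $R_{\lambda,r}(B)$ to $S_d^\circ$ is the virtual local system attached to $R_{\lambda,r}$ by this cover.

Over a point of $\widehat S$ the spaces at the vertices of $\Gamma$ split into $\ell$ eigenlines. The $i$th line receives $\lambda_i$ arrows from the space $V$ at $\infty$. So a representation is a map $V\to\C^a$, up to rescaling the blocks. For $I\subset\{1,\dots,\ell\}$ let $\C^I$ be the sum of the corresponding blocks, of dimension $a_I$. A subrepresentation is a set $I$ together with a subspace of $V$ mapping into $\C^I$. Thus semistability says that $V\to\C^a$ is injective and
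\[\dim(V\cap\C^I)\le ra_I/a\quad\text{for all }I.\]
Stability requires strict inequality for all proper nonempty $I$. These are the Hilbert-Mumford inequalities for $\TT_\lambda$ acting on $\Gr(r,a)$. For $0<r<a$ a general $V$ has $\dim(V\cap\C^I)=\max(0,r+a_I-a)$, so it is stable. For $r\ge a$ stable points exist only if $r=a$ and $\ell=1$.

The stack $\QQ_{d,r}$ is irreducible, so it has stable points exactly when $Y_{\lambda,r}\neq\emptyset$. In that case $\widetilde M_{d,r}$ restricts over $S_d^\circ$ to $(Y_{\lambda,r}\times\widehat S)/\Sg_\lambda$. Proposition \ref{quiver} now gives
\[R_{\lambda,r}=(-v)^{-r(a-r)-1}\sum_k(-1)^k\big[\IH^k(Y_{\lambda,r})\big]\]
as classes of Hodge structures with $\Sg_\lambda$-action, where $v^2=[\Q(-1)]$. The left side involves only Tate structures. There is no cancellation on the right, because $\IH^k$ is pure of weight $k$. Both claims follow.
\end{proof}

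\subsection{The three loop quiver}
Now let $\Gamma$ have one vertex, of weight $1$, and three loops $A^1,A^2,A^3$. The potential $W=\tr A^1[A^2,A^3]$ defines functions on $\QQ_{a,r}$, $\widetilde M_{a,r}$ and $S_a$. Its critical locus in $\QQ_{a,r}$ is the stack $\MM_{a,r}$ of $\C^3$.

Let $\phi_W$ be the vanishing cycle functor, with values in monodromic mixed Hodge modules, normalised to preserve perversity. It commutes with proper direct images. We need two further results. First, $\phi_W$ is a symmetric monoidal functor for $\odot$, by the Thom-Sebastiani theorem \cite[Section 3]{dm}. Second, Davison \cite[Section 5]{dav} proved that
\begin{equation}\label{davison}
\phi_W\,\II(S_j)\cong\Delta_{(j)*}\Q_{\C^3}\otimes\LL^{j^2-1},
\end{equation}
with trivial monodromy. Here $\Sym^j\C^3$ is regarded as a closed subset of $S_j$.

\begin{prop}\label{affine}
The complex $\pi_*\phi_W\,\II(\widetilde M_{a,r})\otimes\LL^{a-a^2}$ has trivial monodromy and is isomorphic to the right hand side of \eqref{decomp} for $X=\C^3$.
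\end{prop}

\begin{proof}
Here $\nu(j)=2j^2$, so $B_j$ is the class of $\mathcal B_j=\II(S_j)\otimes\LL^{-j^2}$. By Propositions \ref{quiver} and \ref{mult} the complexes
\[\pi_*\II(\widetilde M_{a,r})\otimes\LL^{-a^2}\quad\text{and}\quad\bigoplus_{\lambda\vdash a}\big(\IH^*(Y_{\lambda,r})\otimes\mathcal B_{\lambda_1}\odot\dots\odot\mathcal B_{\lambda_\ell}\big)^{\Sg_\lambda}\]
have the same class. Both are pure of weight $0$. Such a complex is the direct sum of its shifted cohomology modules, and the $i$th of these is semisimple of weight $i$ \cite[Section 4.5]{saito}. It is therefore determined by its class, and the two complexes are isomorphic. Apply $\phi_W$ and tensor with $\LL^a$. By \eqref{davison} each factor $\mathcal B_j$ becomes $\Delta_{(j)*}\Q_{\C^3}\otimes\LL^{-1}$, which gives the result.
\end{proof}

\section{Calabi-Yau side}\label{cy_sect}

\subsection{Moduli spaces}
Until section \ref{js_sect}, $X$ is any smooth connected quasi-projective threefold. Choosing bases of $H^0(F)$ and $V$ presents $\MM$ as a quotient by $\GL_a\times\GL_r$ of a scheme affine over $\Sym^aX$. Indeed, over an affine open subset of $X$, this scheme parametrises module structures on $\C^a$ together with linear maps $\C^r\to\C^a$. Semistability is GIT semistability for a character \cite{king}. So $M_{a,r}$ exists and is projective over $\Sym^aX$.

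Let $X^\ell_\circ\subset X^\ell$ be the complement of the diagonals. The sets
\[\Sigma_\lambda=\Delta_\lambda(X^\ell_\circ)=X^\ell_\circ/\Sg_\lambda\]
stratify $\Sym^aX$. Over $\sum\lambda_ix_i\in\Sigma_\lambda$ the stack $\MM$ has one closed point, given by $F=\bigoplus\O_{x_i}^{\oplus\lambda_i}$ and $s=0$. Its stabiliser is
\[G_\lambda=\prod_i\GL_{\lambda_i}\times\GL_r,\]
and this group determines $\lambda$. The open substack $\MM^\circ=\pi^{-1}(\Sigma_{(1^a)})$ is smooth of dimension $\delta-1$.

Recall from \cite[Section 2.1]{joyce} that a d-critical structure on a space cut out by an ideal $J$ in a manifold is a section of $\O/J^2$. Its local lifts $f$ vanish on the reduced space and have all partial derivatives in $J$. At a point where the embedding has minimal dimension, the partial derivatives of any lift generate $J$ \cite[Proposition 2.7]{joyce}. These structures pull back along smooth maps, which is how they are defined on stacks.

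If $X$ is projective Calabi-Yau with $H^1(\O_X)=0$, then $\MM$ is the moduli stack of the complexes $V\otimes\O_X\to F$ \cite[Section 2.4]{toda}. It is d-critical by \cite[Section 3]{bbbj}. If $H^1(\O_X)\ne0$ one can pull back the structure from the stack of sheaves $F$, over which $\MM$ is smooth. From now on we fix an arbitrary d-critical structure on $\MM$.

\subsection{A normal form in families}
Let $U=\prod_i\mathfrak{gl}_{\lambda_i}^3$, with points $u=(A_i^1,A_i^2,A_i^3)_i$. Put $W_i=\tr A^1_i[A^2_i,A^3_i]$ and $W=\sum W_i$. Let $C\subset U$ be the critical scheme of $W$, that is, the scheme of commuting triples. With $H=\Hom(\C^r,\C^a)$, our local model is
\[\NN_\lambda=[C\times H/G_\lambda]\longrightarrow\prod_i\Sym^{\lambda_i}\C^3,\]
with the d-critical structure given by $W$. We stratify the base by the partition of $a$ which records the multiplicities of the points in all the factors.

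Pointwise models of this kind appear in \cite[Section 2.4]{toda} and, with their d-critical structures, in \cite{rs}. We need a model valid along a whole loop. We obtain it by Moser's path method \cite{moser}.

Call an affine Zariski open subset $T'\subset X^\ell_\circ$ \emph{small} if it lies in a product $\prod X_i$ of Zariski open subsets of $X$ with \'etale maps $e_i\colon X_i\to\C^3$. Small open subsets cover $X^\ell_\circ$.

\begin{lem}\label{normal}
Every compact subset of a small open set has an analytic neighbourhood $T$ with the following property. There are a neighbourhood $O$ of the origin in $\prod\Sym^{\lambda_i}\C^3$ and a holomorphic open embedding over $T$
\[\gamma\colon T\times O\to T\times\Sym^aX,\qquad\gamma(t,0)=(t,\Delta_\lambda(t)),\]
which preserves strata and lifts to an isomorphism of analytic d-critical stacks
\[T\times\NN_\lambda|_O\cong(T\times\MM)|_{\gamma(T\times O)}.\]
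This isomorphism preserves semistability and the tautological bundle with fibre $V$. Moreover $\gamma$ is isotopic, through embeddings which preserve strata, to the map induced by a family of coordinate charts centred at the points $t_i$.
\end{lem}

\begin{proof}
\emph{Charts.} Choose a Stein neighbourhood $T$ of the compact set which is relatively compact in the small open set. For a small disc $\DD\subset\C$ about $0$, the local inverses $y\mapsto e_i^{-1}(e_i(t_i)+y)$ give disjoint charts $\DD^3\to X$, depending holomorphically on $t\in T$. Let $U_\DD\subset U$ be the set where all the matrices have eigenvalues in $\DD$, and let $C_\DD=C\cap U_\DD$. The set $U_\DD$ is Stein and star-shaped. It is also saturated, meaning that it is the preimage of a subset of $U\git G_\lambda$. By holomorphic functional calculus the charts give an open embedding
\begin{equation}\label{charts}
T\times[C_\DD\times H/G_\lambda]\to T\times\MM
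\end{equation}
onto the preimage of an open subset of $T\times\Sym^aX$.

\emph{The potential.} Let $J$ be the ideal of $T\times C_\DD\times H$ in $T\times U_\DD\times H$. It is generated by the space $J_2$ of quadrics spanned by the partial derivatives of $W$. By Cartan's Theorem B, the pullback of the d-critical structure lifts to a holomorphic function $f$ on $T\times U_\DD\times H$. Averaging over a maximal compact subgroup makes $f$ invariant under $G_\lambda$. Invariance under the centre of $\GL_r$ shows that $f$ does not depend on $H$.

The partial derivatives of $f$ lie in $J$. Using Theorem B and averaging again, we can write
\[d_uf=\Theta_0\,dW\]
with $\Theta_0\colon T\times U_\DD\to\End(U^*)$ holomorphic and equivariant. Since $f(t,0)=0$ and $dW$ is homogeneous of degree $2$,
\begin{equation}\label{radial}
f(t,u)=\int_0^1\big\langle u,\Theta_0(t,\tau u)\,dW(u)\big\rangle\,\tau^2d\tau.
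\end{equation}

\emph{The cubic term.} By \eqref{radial} the expansion of $f$ in $u$ starts with a cubic $f_3(t,\cdot)$ in the image of $(U^*\otimes J_2)^{G_\lambda}$. As a representation, $J_2=\bigoplus_i\mathfrak{sl}_{\lambda_i}^{\oplus3}$. So this image is spanned by the functions $\tr A_i^k[A_i^l,A_i^m]$. These are alternating in $k,l,m$. Hence
\[f_3=\sum_{\lambda_i\ge2}c_i(t)W_i\]
with $c_i$ holomorphic. The embedding has minimal dimension at $(t,0,0)$, so the partial derivatives of $f$ generate $J$ there. The $t$-derivatives vanish to third order in $u$. Therefore the partial derivatives of $f_3(t,\cdot)$ span $J_2$, and no $c_i$ has a zero. Precompose the $i$th chart with $(y_1,y_2,y_3)\mapsto(y_1/c_i(t),y_2,y_3)$, and shrink $T$ and $\DD$. We may thus assume $f_3=W$.

\emph{The higher terms.} Put $f'=f-W$ and $\Theta(t,u)=\Theta_0(t,u)-\Theta_0(t,0)$. Comparing quadratic terms gives $\Theta_0(t,0)\,dW=dW$. With \eqref{radial} this yields
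\[d_uf'=\Theta\,dW,\qquad f'=\langle\xi,dW\rangle,\qquad\xi=\int_0^1\Theta(t,\tau u)^{\mathsf T}u\,\tau^2d\tau.\]
Let $f_\tau=W+\tau f'$, so that $d_uf_\tau=(1+\tau\Theta)\,dW$. On an invariant neighbourhood of $T\times\{0\}$ the matrices $1+\tau\Theta$, $0\le\tau\le1$, are invertible. There the equivariant vector fields
\[\eta_\tau=-(1+\tau\Theta^{\mathsf T})^{-1}\xi\]
satisfy $\langle\eta_\tau,d_uf_\tau\rangle=-f'$. They are tangent to the fibres over $T$ and vanish on $T\times\{0\}$. So their flow $\Phi_\tau$ exists up to time $1$ on an invariant neighbourhood of $T\times\{0\}$, and $f_\tau\circ\Phi_\tau=W$. The equations $d_uf_\tau=0$ define $T\times C$ for every $\tau$, so $\Phi_\tau$ preserves this analytic subspace. The composition of \eqref{charts} with $\Phi_1\times\mathrm{id}_H$ therefore pulls the d-critical structure back to that of $W$.

\emph{Descent.} The map $U\to U\git G_\lambda$ takes closed invariant sets to closed sets in the analytic topology \cite{neeman}. So every invariant neighbourhood of $0$ contains a saturated one. After shrinking $T$, the maps $\Phi_\tau$ and their inverses are thus defined on saturated neighbourhoods of $T\times\{0\}$. They descend to an isotopy of open embeddings $T\times O\to T\times\prod\Sym^{\lambda_i}\C^3$, for $O$ small. This isotopy preserves strata, because the $\Phi_\tau$ preserve closed orbits and their stabilisers. Composing its endpoint with the charts defines $\gamma$. Finally, an equivariant isomorphism of saturated sets preserves the existence of limits under each one-parameter subgroup. It therefore preserves semistability, by the Hilbert-Mumford criterion.
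\end{proof}

\subsection{Orientation}
An orientation of a d-critical stack is a square root of its virtual canonical bundle \cite{joyce}. On a smooth stack that bundle is the square of the canonical bundle, so there is a \emph{canonical} orientation.

\begin{lem}\label{orient}
Up to isomorphism, $\MM$ has a unique orientation whose restriction to $\MM^\circ$ is isomorphic to the canonical one.
\end{lem}

\begin{proof}
Over an analytic open set $O\subset\Sym^aX$, consider pairs consisting of an orientation of $\pi^{-1}(O)$ and an isomorphism with the canonical orientation on $\pi^{-1}(O)\cap\MM^\circ$. Two pairs differ by a $\Z/2$-torsor on $\pi^{-1}(O)$, trivialised on $\pi^{-1}(O)\cap\MM^\circ$. There is a basis of open sets with $\pi^{-1}(O)\cong[C_\DD\times H/G_\lambda]$. This is the quotient of a contractible space by a connected group, so the torsor is trivial. Its intersection with $\MM^\circ$ is nonempty and connected, so the given trivialisation extends uniquely. Thus any two pairs are uniquely isomorphic. It follows that local pairs glue, and by Lemma \ref{normal} it is enough to find one on $\NN_\lambda$.

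Orient $\NN_\lambda$ by the canonical bundle of $[U\times H/G_\lambda]$. Consider the locus where each triple has distinct joint eigenvalues. There this orientation differs from the canonical one by the torsor of square roots of the discriminant of the Hessian of $W$ on the normal bundle \cite[Section 2.4]{joyce}. This is also the torsor of the two families of maximal isotropic subspaces.

Take one block, and a diagonal triple with distinct joint eigenvalues $x_k\in\C^3$. In terms of the off-diagonal entries $y_{kl}\in\C^3$, the quadratic part of the potential is
\[\sum_{k<l}\det(x_k-x_l,\,y_{kl},\,y_{lk}).\]
So the normal space is $\bigoplus_{k\ne l}N_{kl}$ with $N_{kl}=\C^3/\C(x_k-x_l)$, and $N_{kl}$ is paired with $N_{lk}$. Each ordering of the eigenvalues gives a maximal isotropic subspace $\bigoplus_{k<l}N_{kl}$. Since $\dim N_{kl}=2$, any two of these meet in even codimension and so belong to the same family. Taking the sum over the blocks gives a section of the torsor.

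The orientation is algebraic, by the Riemann existence theorem. Indeed, a square root of a line bundle is a double cover of the complement of its zero section which is nontrivial on the fibres.
\end{proof}

We call this orientation \emph{natural} and use it throughout. The proof shows that for $\C^3$, with the d-critical structure of $W$, it is the orientation given by the quiver.

\subsection{BPS sheaves}\label{bps_sect}
We recall how $\BPS_{a,r}$ acquires its Hodge structure, following the approximation by proper maps in \cite[Section 4.1]{dm}. Let $M^N$ parametrise semistable triples together with a linear map $\C^N\to V$ whose image lies in no proper subtriple of the same slope. It is a GIT quotient for a perturbed character, and has a projective morphism $q$ to $M_{a,r}$. It is also open in the vector bundle $\Hom(\C^N,V)$ over $\MM^{ss}$, with complement of codimension at least $N-r+1$ in each fibre. So $M^N$ is an oriented d-critical scheme, and for $N\gg0$
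\[\BPS_{a,r}={}^p\mathcal H^{1-Nr}(q_*\varphi_{M^N}).\]

By \cite[Theorem 6.9]{bbdjs} the vanishing cycle sheaf of an oriented d-critical locus, algebraic or analytic, is a mixed Hodge module with a monodromy operator. We twist $\varphi$ so that it is the constant Hodge module on the part lying over $\MM^\circ$, and then forget the operator. Only projective direct images are involved. Hence the Hodge modules
\[K^i=\mathcal H^i\big(\pi_*\BPS_{a,r}[-\delta]\big)\]
can be computed analytically locally on $\Sym^aX$. The same construction applies to $\NN_\lambda$. The isomorphism of Lemma \ref{normal} identifies the spaces $M^N$, again by the Hilbert-Mumford criterion. It also identifies the good moduli spaces, which are categorical quotients in the analytic category.

For $\C^3$, the Hessian of $W$ along $\MM^\circ$ has rank $2(a^2-a)$. So our $\varphi$ is $\phi_W(\Q[\dim\QQ_{a,r}])(a^2-a)$. By \cite[Theorem A]{dm}, the first perverse cohomology of the direct image of $\phi_W(\Q[\dim\QQ_{a,r}])$ from the semistable stack is $\phi_W\II(\widetilde M_{a,r})[\dim\QQ_{a,r}+1]$. This gives
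\[\BPS_{a,r}[-\delta]=\phi_W\,\II(\widetilde M_{a,r})\otimes\LL^{a-a^2}.\]
Thus Proposition \ref{affine} is Theorem \ref{main} for $\C^3$ with its standard d-critical structure.

\subsection{Proof of Theorem \ref{main}}
\subsubsection{Local structure}
Apply Lemma \ref{normal} at a point of $X^\ell_\circ$ and at a point of $(\C^3)^\ell_\circ$. Orientations are locally unique, by the proof of Lemma \ref{orient}. So near any point of $\Sigma_\lambda$, the module $K^i$ is identified with the corresponding module for $\C^3$ by a biholomorphism which preserves strata. By Proposition \ref{affine}, $K^i$ is pure of weight $i$ and constructible for our stratification. By \cite[Section 4.5]{saito} and decomposition by strict support,
\[\pi_*\BPS_{a,r}[-\delta]\cong\bigoplus_iK^i[-i],\qquad K^i=\bigoplus_{\lambda\vdash a}\IC(\Sigma_\lambda,L_{\lambda,i}).\]
Here $L_{\lambda,i}$ is a variation of Hodge structure on $\Sigma_\lambda$. Its local system is the restriction of the cohomology sheaf of $K^i$ in degree $-3\ell$. It is of Tate type, since this is so for $\C^3$. It is therefore determined by its weight and its monodromy.

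\subsubsection{Monodromy along ordered configurations}
We claim that $L_{\lambda,i}$ becomes constant on $X^\ell_\circ$. A nonempty small open set $T'$ is Zariski dense, so $\pi_1(T')\to\pi_1(X^\ell_\circ)$ is onto. Apply Lemma \ref{normal} to the image of a loop in $T'$, taking for $O$ a product of symmetric powers of a polydisc.

The stack $T\times\NN_\lambda|_O$ now has two orientations, one from $\MM$ and one from $\NN_\lambda$. Since $\NN_\lambda|_O$ is simply connected, they differ by a torsor pulled back from $T$. Both are canonical over the open stratum, so this torsor is trivial. Hence the pullback of $K^i$ to $T\times O$ under $\gamma$ is also a pullback from $O$. Restricting its cohomology sheaf in degree $-3\ell$ to $T\times\{0\}$, we see that $\Delta_\lambda^*L_{\lambda,i}$ is constant on $T$. The loop therefore acts trivially, which proves the claim.

\subsubsection{Permutations}
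It follows that $L_{\lambda,i}$ comes from a representation of $\Sg_\lambda$, through the cover $X^\ell_\circ\to\Sigma_\lambda$. To identify it, apply Lemma \ref{normal} to the partition $(a)$ and one point $x\in X$. We get an embedding
\[\gamma\colon O=\Sym^a\DD^3\to\Sym^aX\]
which pulls $K^i$ back to the corresponding module for $\C^3$. On each stratum, $\gamma$ is homotopic to the map induced by a chart. So it pulls the $\Sg_\lambda$-cover of $\Sigma_\lambda$ back to the standard cover $(\DD^3)^\ell_\circ$. The latter is connected. Hence the representation defining $L_{\lambda,i}$ is the same for $X$ as for $\C^3$.

Finally, $\Delta_\lambda$ is finite and $X^\ell$ is smooth. So the intersection complex attached to a representation $R$ of $\Sg_\lambda$ is $(R\otimes\Delta_{\lambda*}\Q_{X^\ell})^{\Sg_\lambda}[3\ell]$. Thus \eqref{decomp} for $\C^3$ implies \eqref{decomp} for $X$. The statement about $\IH^*(Y_{\lambda,r})$ is in Proposition \ref{mult}. \qed

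\begin{rmk}
By the proof of Lemma \ref{orient}, any other orientation of $\MM$ differs from the natural one by a $\Z/2$-torsor pulled back from $\Sym^aX$. It tensors \eqref{decomp} with the corresponding local system. If $H^1(X,\Z/2)=0$ there is no other orientation.
\end{rmk}

\subsection{Comparison with Joyce-Song invariants}\label{js_sect}
The map $H\mapsto\sum_k\dim H^k(-v)^k$ on graded vector spaces, with the Koszul sign rule, respects $\lambda$-operations. So Theorem \ref{main}, Proposition \ref{mult} and \eqref{universal} give
\begin{equation}\label{betti}
\Omega(a,r;v)=\Omega_{a,r}(B)\quad\text{for}\quad\Lambda=\Q(v),\quad B_j=-v\,\omega_X(v).
\end{equation}
In other words the BPS Betti numbers satisfy \eqref{wall}, with $\Omega_{j,0}=\omega_X(v)$.

\begin{proof}[Proof of Corollary \ref{numbers}]
The first statement is the hypercohomology of \eqref{decomp}. The Lefschetz number of $\sigma$ on $X^\ell$ is $\chi^{c(\sigma)}$, so $\Omega(a,r;1)$ equals the right hand side of \eqref{closed}. For $\chi>0$ the term of $\lambda$ in that sum is the dimension of $(\IH^*(Y_{\lambda,r})\otimes(\Q^\chi)^{\otimes\ell})^{\Sg_\lambda}$. It is nonnegative, and equals $\binom ar\chi$ for $\lambda=(a)$.

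It remains to prove $\Omega(a,r;1)=\Omega(a,r)$. The elements
\[\mathsf e_{a,r}=(-1)^{r(a-r)}\frac{z^{(a,r)}}{v-v^{-1}}\]
satisfy $[\mathsf e_\beta,\mathsf e_{\beta'}]=(-1)^{\langle\beta,\beta'\rangle}[\langle\beta,\beta'\rangle]_v\,\mathsf e_{\beta+\beta'}$. For the data \eqref{betti} we have
\[\log E_\mu=-\sum_{r/a=\mu}\ \sum_{n\mid(a,r)}\frac{\psi_n(\Omega_{a/n,r/n})}{n[n]_v}\,\mathsf e_{a,r}.\]
All these coefficients are regular at $v=1$. So by the Baker-Campbell-Hausdorff formula we may set $v=1$ in \eqref{wall}. We get a factorisation in the group of the Lie algebra with bracket $(-1)^{\langle\beta,\beta'\rangle}\langle\beta,\beta'\rangle\mathsf e_{\beta+\beta'}$. Its initial data are $\Omega_{j,0}=-\chi$, $\Omega_{0,1}=1$, and $\Omega_{0,r}=0$ for $r>1$.

In the Hall algebra of triples, the two filtrations used in Proposition \ref{quiver} give the identity \eqref{wall} for the series of semistable stacks of slope $\mu$. The logarithms of these series lie in the Lie algebra of virtual indecomposables. The Joyce-Song integration map is a homomorphism from that Lie algebra to the one above, and sends them to $-\sum_{r/a=\mu}\overline{\dt}(a,r)\mathsf e_{a,r}$. See \cite[Theorem 5.14]{js}, and \cite[Section 3]{toda} for the category of triples. The initial data are the same as ours, by \cite[Sections 6.1 and 6.3]{js}. Uniqueness of the factorisation and M\"obius inversion give $\Omega(a,r;1)=\Omega(a,r)$.
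\end{proof}

\begin{exa}
For $r=1$ we have $M_{a,1}=\Hilb^aX$, $\delta=3a$ and $Y_{\lambda,1}=\prod_i\PP^{\lambda_i-1}$. So
\[\bigoplus_{a\ge0}H^{*-3a}(\Hilb^aX,\varphi)\,t^a\cong\Sym\Big(\bigoplus_{j\ge1}H^*(X\times\PP^{j-1})\otimes\LL^{j-1}\,t^j\Big).\]
This is the cohomological form of the motivic formula of \cite{bbs}.
\end{exa}

\section{From BPS sheaves to GW}\label{gw_sect}

\subsection{Higher genus invariants}
Take the toric surface of the introduction, a graded partition $P$ of $a$, and distinct points $x^j_k\in D_1$ and $y\in D_2$ away from the torus fixed points. Blow up $y$, and blow up the length $j$ subscheme of $D_1$ at each $x^j_k$. Regard the resulting $A_{j-1}$ singularities as smooth orbifold points. Let $E$ and $E^j_k$ be the exceptional curves.

Let $\beta$ be the pullback of the curve class with intersection numbers $a,r,h$ with $D_1,D_2,D_{out}$. Consider genus $g$ stable log maps of class
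\[\beta-rE-\sum p^j_kE^j_k\]
which meet the strict transform of the toric boundary at one point, with contact order $h$ along $D_{out}$. Their moduli space has virtual dimension $g$. Following \cite[Section 2]{bou}, we define $N_g[P,r]$ as the integral of $(-1)^g$ times the top Chern class of the Hodge bundle against the virtual class. For $g=0$ these are the orbifold invariants of \cite[Section 5]{gps}, which are the ones used in \cite{sto}.

\subsection{The quantum commutator formula}
We state the orbifold case of Bousseau's main theorem \cite[Section 3]{bou} for these surfaces. Take finitely many variables $t^j_k$, and in the quantum torus with $v=e^{i\hbar/2}$ put
\[H_0=\sum_{j,k,n}\frac{(-1)^{n-1}(t^j_k)^n}{n(v^{jn}-v^{-jn})}\,z^{(jn,0)},\qquad H_\infty=\sum_n\frac{(-1)^{n-1}}{n(v^n-v^{-n})}\,z^{(0,n)}.\]
The theorem says that the factorisation $e^{H_0}e^{H_\infty}=e^{H_\infty}(\prod_{\infty>\mu>0}e^{H_\mu})e^{H_0}$ is given by
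\begin{equation}\label{bousseau}
H_\mu=-i\sum_{r/a=\mu}\ \sum_{|P|=a}\ \sum_{g\ge0}N_g[P,r]\,\hbar^{2g-1}\prod_{j,k}(t^j_k)^{p^j_k/j}\,z^{(a,r)}.
\end{equation}

\subsection{Proof of Theorem \ref{gw}}
Put $t^j_k=-s^j_k$ and let the number of variables grow. Let $\Lambda$ be the ring of symmetric functions in the sets $s^1,s^2,\dots$ over $\Q(v)$, with $\psi_n(s^j_k)=(s^j_k)^n$. Take
\begin{equation}\label{alphabet}
B_j=-v\,\mathsf p_1(s^j)/[j]_v.
\end{equation}
Since $[j]_{v^n}(v^n-v^{-n})=v^{jn}-v^{-jn}$, formula \eqref{ray} gives $E_0=e^{H_0}$ and $E_\infty=e^{H_\infty}$. By uniqueness, $E_\mu=e^{H_\mu}$ for every $\mu$. Comparing \eqref{ray} with \eqref{bousseau}, and using $v^{-n}-v^n=-2i\sin(n\hbar/2)$, we obtain
\begin{equation}\label{master}
F_{a,r}=(-1)^{r(a-r)+1}\sum_{n\mid(a,r)}\frac{\psi_n\big(\Omega_{a/n,r/n}(B)\big)}{2n\sin(n\hbar/2)}.
\end{equation}
In particular $F_{a,r}$ is a symmetric function, as asserted in the introduction.

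The substitution \eqref{subst} is a homomorphism of $\lambda$-rings $\Lambda\to\Q(v)$ which sends $B_j$ to $-v\,\omega_X(v)$. Applying it to \eqref{master} and using \eqref{betti} proves (1).

For (2), take the coefficient of $\prod_js^j_1\cdots s^j_{k_j}$ in \eqref{master}. On the left it is $(-1)^\ell\sum_gN_g[P_\lambda,r]\hbar^{2g-1}$. On the right, no term containing a power sum $\mathsf p_n$ with $n\ge2$ contributes. This leaves $n=1$, the summand $R_{\lambda,r}(B)$ of \eqref{universal}, and the identity element of $\Sg_\lambda$. So the coefficient is
\[\frac{(-1)^{r(a-r)+1}}{2\sin(\hbar/2)}\cdot\frac{(-v)^\ell}{\prod_i[\lambda_i]_v}\,\dim R_{\lambda,r}.\]
Proposition \ref{mult} now gives (2).

For (3), the graded $\Sg_\lambda$-representation $\IH^*(Y_{\lambda,r})$ is recovered from \eqref{decomp} as the monodromy of the summands with support $\overline\Sigma_\lambda$. Given $X$, the complexes $\pi_*\BPS_{a,r}$ are therefore equivalent to the $R_{\lambda,r}$. The elements $\psi_n(B_j)$ given by \eqref{alphabet} are algebraically independent over $\Q(v)$, so the $R_{\lambda,r}$ are equivalent to the $\Omega_{a,r}(B)$. Finally \eqref{master} can be inverted by induction on $\gcd(a,r)$. So the $\Omega_{a,r}(B)$ are equivalent to the series $F_{a,r}$, whose coefficients are the $N_g[P,r]$ up to sign. \qed

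\section{Appendix}
We work out the charge $(4,2)$, for which there are strictly semistable sheaves. Let $x_{kl}$ be the Pl\"ucker coordinates on $\Gr(2,4)$, with the relation $x_{12}x_{34}=x_{13}x_{24}-x_{14}x_{23}$.

For $\lambda=(4)$ the quotient is $\Gr(2,4)$ itself. For $\lambda=(3,1)$ a semistable plane meets $\C^3$ in a line and projects to a plane in $\C^3$ containing that line. The quotient is the flag variety $\mathrm{Fl}_3$. For $\lambda=(2,2)$ the invariants are generated by $x_{13},x_{14},x_{23},x_{24}$, so the quotient is $\PP^3$. For $\lambda=(2,1,1)$ they are generated by the $x_{k3}x_{l4}$ with $k,l\le2$. The quotient is $\PP^1\times\PP^1$, and $\Sg_2$ exchanges the factors. For $\lambda=(1^4)$ they are generated by $x_{13}x_{24}$ and $x_{14}x_{23}$, so the quotient is $\PP^1$. The terms of \eqref{closed} are therefore as follows.
\[\renewcommand\arraystretch{1.4}
\begin{array}{c|ccccc}
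\lambda&(4)&(3,1)&(2,2)&(2,1,1)&(1^4)\\\hline
Y_{\lambda,2}&\Gr(2,4)&\mathrm{Fl}_3&\PP^3&\PP^1\times\PP^1&\PP^1\\
\text{term}&6\chi&6\chi^2&4\binom{\chi+1}2&2\chi^3+\chi^2&2\binom{\chi+3}4
\end{array}\]
Their sum gives
\[\Omega(4,2)=-\frac1{12}\big(\chi^4+30\chi^3+119\chi^2+102\chi\big).\]
This agrees with the value in \cite[Section 1.3]{toda}. At $\chi=1$ it is the coefficient $-21$ of $t^4$ in the rank $2$ series of \cite{sto}. Each column also determines a series of curve counts. For instance, by Theorem \ref{gw}(2) the fourth column gives
\[\sum_{g\ge0}N_g[P_{(2,1,1)},2]\,\hbar^{2g-1}=\frac{[2]_v^2}{2\sin(\hbar/2)\,[2]_v}=\cot(\hbar/2).\]

\end{document}
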